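\documentclass[10pt]{amsart}

\usepackage{amssymb, amsmath, amsthm, amsfonts}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rems}[theorem]{Remarks}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
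\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\XBB}{\overline{X}^{BB}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\Gl}{\mathrm{Gl}}
\newcommand{\Sl}{\mathrm{Sl}}

\title[The optimal level for strong hyperbolicity]{The optimal level for the strong hyperbolicity of locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $n=7$ or $n\geq 9$, then every subvariety of a quotient of a bounded symmetric domain by a principal congruence subgroup of level $n$ is of general type, whatever the domain and the group, and that the Baily-Borel compactification is Kobayashi hyperbolic. Both statements admit counterexamples for each of the remaining values of $n$. For the Siegel modular varieties $\cA_g(n)$ they hold exactly when $n\geq 7$.
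\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Brody \cite{Brody}, a compact complex space is Kobayashi hyperbolic exactly when it receives no non-constant holomorphic map from $\bC$. For projective varieties, this analytic property is expected to have an algebraic counterpart.

\begin{conj}[Green-Griffiths, Lang, cf. \cite{GG, Lang}]
A projective complex variety is hyperbolic if and only if all its subvarieties are of general type.
\end{conj}

This paper is concerned with the quotients $X=\Gamma\backslash\cD$ of bounded symmetric domains by torsion-free arithmetic groups, and with their Baily-Borel compactifications $\XBB$. Modular curves show that both sides of the conjecture can fail for $\XBB$. Away from the boundary, both are known to hold on a finite cover.

\begin{theorem}[Nadel \cite{Nadel}, Brunebarbe {\cite[theorem 1.3]{Bru}}]\label{known}
Every arithmetic group of automorphisms of $\cD$ has a finite index subgroup $\Gamma$ such that the entire curves in a compactification of $\Gamma\backslash\cD$ lie in the boundary, and such that every subvariety of $\Gamma\backslash\cD$ is of general type.
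\end{theorem}

See \cite{Bru20, Deng} for extensions to variations of Hodge structures. The known quantitative forms of theorem \ref{known} deteriorate with the size of $\cD$. For a general domain, Cadorel \cite{Cad} requires a ramification order at infinity which is at least quadratic in $\dim \cD$. For the moduli space $\cA_g(n)$ of principally polarized abelian varieties with a level-$n$ structure, the bound $n>12g$ of \cite{Bru} was lowered in \cite{Cad} to $n>6g$, which is also Rousseau's bound for entire curves \cite{Rou}. The uniform bound $n\geq 54$ of \cite{Cad} holds only outside a proper closed subset. Much better bounds are available for ball quotients and Hilbert modular varieties, whose cusps are isolated points \cite{BT1, BT2, Cad-ball, Mem}.\\

We show that an absolute level is enough in all cases, and we determine exactly which levels have this property. Let $\bG$ be the adjoint $\bQ$-group in which $\Gamma$ is arithmetic, and $\fg$ its Lie algebra over $\bQ$.

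\begin{defn}\label{level}
We say that $\Gamma$, or $\Gamma\backslash\cD$, \emph{has level $n$} if $\Gamma$ stabilizes a lattice $\Lambda\subset\fg$ and acts trivially on $\Lambda/n\Lambda$.
\end{defn}

This covers the principal congruence subgroup of level $n$ attached to any rational matrix embedding of any reductive group with adjoint group $\bG$, together with all its finite index subgroups, cf. lemma \ref{level-lemma}.

\begin{theorem}[Main result]\label{main}
Assume that $n=7$ or $n\geq 9$. If $X$ is an arithmetic locally symmetric variety of level $n$, then every subvariety of $\XBB$ is of general type, and $\XBB$ is Kobayashi hyperbolic.

For each of the other positive integers $n$, there is an arithmetic locally symmetric curve of level $n$ and geometric genus at most one.
\end{theorem}

\begin{rems}
\begin{enumerate}
\item The domain may be reducible or exceptional, and there is no condition on its dimension, on its rank, or on the $\bQ$-form $\bG$.
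\item The exception $n=8$ is caused by the modular curve $X_0(32)$.
\item We deduce theorem \ref{main} from a criterion which involves no congruence condition. We attach a \emph{width} to every local monodromy, generalizing the width of a cusp of a modular curve, and prove that a subvariety is of general type when all its widths exceed $2\pi$, cf. theorem \ref{precise}.
\end{enumerate}
\end{rems}

For the Siegel half-spaces the exception disappears (cf. section \ref{Siegel}).

\begin{theorem}\label{main-Ag}
Let $g\geq 1$. All subvarieties of $\cA_g(n)$ are of general type if and only if $n\geq 7$. This is also equivalent to the Kobayashi hyperbolicity of the Baily-Borel compactification of $\cA_g(n)$.
\end{theorem}

The proof does not depend on the type of the polarization. It therefore gives the optimal form of Nadel's theorem on level structures over function fields.

\begin{cor}\label{function-fields}
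Let $A$ be a non-isotrivial abelian variety, of any dimension, over the function field of a complex curve of genus $0$ or $1$. If all the $n$-torsion points of $A$ are rational, then $n\leq 6$.
\end{cor}

On the arithmetic side, the Bombieri-Lang conjecture now predicts that $\cA_g(7)$ has finitely many points over any given number field, for every $g$.

Brunebarbe obtains general type as a consequence of the bigness of the cotangent bundle \cite[theorem 7.1]{Bru}. This stronger property also holds from an absolute level on. We do not know whether the following bounds are optimal.

\begin{theorem}\label{main-cotangent}
Let $X$ be an arithmetic locally symmetric variety of level $n$, with $n\in\{13,15\}$ or $n\geq 17$, or let $X=\cA_g(n)$ with $n\geq 13$. Then every smooth projective variety birational to a subvariety of $\XBB$ has a big cotangent bundle.
\end{theorem}

\vspace{0.3cm}

As in \cite{Mum, Bru}, we compare the poles of some natural differential forms with the vanishing at infinity that the automorphic line bundle $\cL$ can afford. We do this separately along each boundary divisor of a subvariety, in terms of the logarithm $N$ of its monodromy. For an integer $c(N)$ which measures the size of $N$, the poles have order at most $c(N)/4$ per copy of $\cL$, while $\cL$ can vanish to order $c(N)w(N)/8\pi$, where $w(N)$ is the width. The factor $c(N)$ cancels, and with it the dependence on $\cD$.

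The vanishing is produced in section \ref{potential} by a $\Gamma$-invariant potential on $\cD$. When the cusps are isolated, such potentials are built on disjoint horoballs by Bakker and Tsimerman \cite{BT1, BT2}, following Hwang and To \cite{HT}; compare also the cusp closing of \cite{HS}. In higher rational rank the horoballs necessarily overlap. We treat them all at once, by maximizing a strictly concave function on the cone over the rational Tits building. This is a variant of the canonical filtration of a euclidean lattice of Stuhler and Grayson \cite{Stu, Gra}, in the variational form found in \cite{Cor}.

The differential forms are constructed in section \ref{forms}. Over a curve, Arakelov inequalities involving the ranks of the local monodromies are due to Peters and Jost-Zuo \cite{Pet, JZ}. In higher dimension, the iterated Higgs field used in \cite{VZ, Bru} loses a factor $2$. We recover this factor by applying Kempf's instability flag to the Higgs field, in the manner of Ramanan and Ramanathan \cite{RR}; relative invariants play a similar role over curves in \cite{BCGT}. A theorem of Campana and P\u{a}un then yields general type.

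\subsection{Notations}
Varieties and subvarieties are complex, irreducible and of positive dimension. A \emph{log pair} $(Y,E)$ is either a smooth projective variety with a simple normal crossing divisor, or $Y=\bC$ with a closed discrete subset. We write $E=\sum E_i$ for the decomposition into components. A \emph{transversal disc} is a coordinate disc centered at a smooth point of $E$, whose coordinate $q$ is a local equation of $E$.

\section{Some criteria of positivity}

This section gathers the facts about positivity that we use. A real divisor class on a smooth projective variety is pseudoeffective if it contains a closed positive current. A line bundle is big if it has a singular metric of semipositive curvature which is smooth and positively curved on some non-empty open set \cite[theorem 1.2]{Bou}.

\begin{lem}\label{extension}
Let $(Y,E)$ be a log pair, $U\subset Y$ an open set and $\varphi$ a plurisubharmonic function on $U-E$. If $\varphi\leq o(\log|q|^{-1})$ on each transversal disc, then $\varphi$ extends to a plurisubharmonic function on $U$.
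\end{lem}

\begin{proof}
Work in a small polydisc around a smooth point of $E$. The maximum principle, applied on each disc to $\varphi+\varepsilon\log|q|$, bounds $\varphi$ by its supremum on a set $|q|=\mathrm{const}$. So $\varphi$ is locally bounded above and extends. It then extends across the singular locus of $E$, which has codimension two.
\end{proof}

\begin{theorem}[Campana-P\u{a}un {\cite[theorem 7.11]{CP}}]\label{CP}
A smooth projective variety $Y$ is of general type if, for some $m\geq1$, there is a non-zero map from a big line bundle to $(\Omega^1_Y)^{\otimes m}$.
\end{theorem}

\begin{lem}[{\cite[lemmas 2.4 and 2.5]{Bru}}]\label{big-criterion}
Let $Y$ be a smooth projective variety, $\cH$ a big line bundle and $\cF$ a torsion-free sheaf which is weakly positive in the sense of Viehweg. If there is a non-zero map $\cF\otimes\cH\to S^k\Omega^1_Y$ with $k\geq1$, then $\Omega^1_Y$ is big.
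\end{lem}

Here a vector bundle is called big if its tautological line bundle is big. The bigness of $\Omega^1_Y$ is a birational invariant of the smooth projective variety $Y$.

\section{Arithmetic locally symmetric varieties}

We now fix the group-theoretic setting. Our references are \cite{BB, Borel} and \cite[chapter III]{AMRT}.

\subsection{Generalities}
Let $\bG$ be a connected adjoint semisimple $\bQ$-group whose symmetric space $\cD$ is a bounded symmetric domain. We allow $\bG(\bR)$ to have compact factors. Let $B$ be the Killing form of $\fg=\Lie\bG$. A point $z\in\cD$ gives a Cartan involution $\sigma_z$, a decomposition $\fg_\bR=\fk_z\oplus\fp_z$, and a scalar product $\langle x,y\rangle_z=-B(x,\sigma_zy)$. The adjoint of $\ad x$ is $-\ad(\sigma_z x)$, so that $\|x\|_z$ is the Hilbert-Schmidt norm of $\ad x$. We identify $T_z\cD$ with $\fp_z$ and call $J$ its complex structure.

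Let $\omega=-\ddb\log\|e\|^2$, where $e$ is a local frame of the canonical bundle of $\cD$, endowed with an invariant metric. The Ricci tensor of $\cD$ is $-\frac12B$. Hence, for $\xi\in\fp_z$ and for a function $u$ of class $C^2$,
\begin{equation}\label{Levi}
2\,\omega(\xi,J\xi)=\|\xi\|_z^2,\qquad 2\,\ddb u(\xi,J\xi)=\Hess u(\xi,\xi)+\Hess u(J\xi,J\xi).
\end{equation}

At a base point we write $\fg_\bC=\fp^+\oplus\fk_\bC\oplus\fp^-$, where $\fp^+$ is the holomorphic tangent space. These are the spaces of weight $1,0,-1$ of a cocharacter $\zeta$ of $\bG_\bC$. The subalgebras $\fp^\pm$ are abelian and dual to each other under $B$. We denote by $K$ the centralizer of $\zeta$ in $\bG(\bC)$, a connected \emph{complex} reductive group. Cocharacters are identified with their derivatives in $\fg_\bC$.

Throughout, $\Gamma\subset\bG(\bQ)\cap\bG(\bR)^+$ is an arithmetic subgroup and $X=\Gamma\backslash\cD$.

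\begin{lem}\label{level-lemma}
\begin{enumerate}
\item Let $\bG'\subset\mathbf{Gl}_m$ be a connected reductive $\bQ$-group with adjoint group $\bG$. If $\Gamma$ is contained in the image of $\bG'(\bQ)\cap\ker(\Gl_m(\bZ)\to\Gl_m(\bZ/n\bZ))$, then $\Gamma$ has level $n$.
\item If $\Gamma$ has level $n\geq3$, then it is neat, and all the positive-dimensional strata of $\XBB$ are arithmetic locally symmetric varieties of level $n$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), identify $\fg$ with the derived algebra of $\Lie\bG'$ and take $\Lambda=\fg\cap M_m(\bZ)$.

In (2), the eigenvalues of $\Ad\gamma$ for $\gamma\in\Gamma$ are units congruent to $1$ modulo $n\overline{\bZ}$. The only root of unity with this property is $1$, so $\Gamma$ is neat. A stratum has the form $\Gamma_F\backslash F$, where $F$ is a rational boundary component. Its normalizer $\bP$ is a parabolic $\bQ$-subgroup, $F$ is the symmetric space of an adjoint $\bQ$-quotient $\bG_F$ of $\bP$, and $\Gamma_F$ is the image of $\Gamma\cap\bP(\bQ)$. The group $\Gamma\cap\bP(\bQ)$ acts trivially modulo $n$ on the primitive sublattice $\Lambda\cap\Lie\bP$, hence also on its image in $\Lie\bG_F$.
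\end{proof}

\subsection{Rational filtrations}
An \emph{apartment} is the real Lie algebra $\fa$ of a maximal $\bQ$-split torus of $\bG$. It gives a decomposition $\fg=\bigoplus_\alpha\fg_\alpha$ over $\bQ$, indexed by the \emph{weights} $\alpha\in\fa^\vee$, that is, by the rational roots and $0$.

\begin{prop}[Baily-Borel, cf. {\cite[\S2.9]{BB}} and {\cite[chapter III, \S\S 2.3 and 2.5]{AMRT}}]\label{roots}
An apartment $\fa$ has a $B$-orthogonal basis $h_1,\dots,h_s$, with dual basis $\epsilon_1,\dots,\epsilon_s$, such that:
\begin{enumerate}
\item Each $h_i$ lies in a $\bQ$-simple factor of $\fg$. The roots of such a factor are the $\pm\epsilon_i\pm\epsilon_j$ $(i\neq j)$, the $\pm2\epsilon_i$, and possibly the $\pm\epsilon_i$, for the indices $i,j$ belonging to that factor.
\item If $\fa\subset\fp_z$, then $Jh_i\in(\fg_{2\epsilon_i}\oplus\fg_{-2\epsilon_i})_\bR$.
\end{enumerate}
\end{prop}

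The second assertion reflects the fact that the $h_i$ are sums, over disjoint sets of indices, of the coroots attached to the factors of a maximal polydisc. The $\pm h_i$ are the coroots of the longest roots of the factors, so the basis is canonical up to order and signs.\\

An element $\chi\in\fa$ defines a filtration of $\fg$ by the $\bQ$-subspaces $\fg_\chi^{\geq t}=\bigoplus_{\alpha(\chi)\geq t}\fg_\alpha$, $t\in\bR$, and is determined within $\fa$ by this filtration. Let $\cB$ be the set of all the filtrations so obtained. We regard the apartments as subsets of $\cB$, and call their closed Weyl chambers simply \emph{chambers}.

The maximal $\bQ$-split tori of a parabolic $\bQ$-subgroup $\bP$ are conjugate under $\bP(\bQ)$, and any two parabolic $\bQ$-subgroups contain a common one. This has the following consequences. A chamber, with its linear structure, depends only on the corresponding minimal parabolic subgroup. Any two chambers lie in a common apartment. Two apartments containing $\chi$ are conjugate under an element of $\bG(\bQ)$ fixing $\chi$. Moreover, $\Gamma$ has finitely many orbits on the set of chambers \cite[proposition 15.6]{Borel}.

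After changing signs, a chamber is the product over the simple factors of cones $\epsilon_{i_1}\geq\dots\geq\epsilon_{i_r}\geq0$. It is spanned by the elements $h_{i_1}+\dots+h_{i_j}$, which we call its \emph{vertices}. At a vertex, the weights take their values in $\{0,\pm1,\pm2\}$.

\begin{lem}\label{lift}
Let $C\subset\fa$ be a chamber and $z\in\cD$. There is a linear isometric embedding $\iota:\fa\to\fp_z$ such that, for $\chi\in C$, the element $\chi_z:=\iota(\chi)$ is the only one in $\fp_z$ whose eigenspaces define the filtration $\chi$ on $\fg_\bR$. If $e_i=\iota(h_i)/\|\iota(h_i)\|_z$, then the $2s$ vectors $e_i,Je_i$ are orthonormal, and
\[ |\ad\chi_z|\,(Je_i)=2\,|\epsilon_i(\chi)|\,Je_i .\]
\end{lem}

Here $|\ad\chi_z|$ is the absolute value of the self-adjoint operator $\ad\chi_z$.

\begin{proof}
Let $\bP$ be the minimal parabolic subgroup of $C$, and choose $z'$ with $\fa\subset\fp_{z'}$. There is $p\in\bP(\bR)^+$ with $pz'=z$, and we take $\iota=\Ad p$. Uniqueness holds because a filtration has only one orthogonal splitting. The rest follows from proposition \ref{roots}, since distinct weight spaces of $\iota(\fa)$ are orthogonal.
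\end{proof}

\section{The adjoint variation of Hodge structures}\label{VHS}

In this section we recall the behaviour at infinity of the variation of Hodge structures carried by $\fg$, and we define the width. From now on $\Gamma$ is neat.

\subsection{Nilpotent elements}
For a nilpotent element $x\in\fg_\bC$, set
\[ c(x)=\sum_{j\geq1}j\cdot\rk(\ad x)^j .\]
We write $\mathfrak{sl}_2$-triples as $(x,h,x^-)$, with $[h,x]=2x$ and $[x,x^-]=h$. A Jordan block of size $m$ of $\ad x$ contributes $(m^3-m)/6$ to $c(x)$, and twice as much to $B(h,h)$. Therefore
\begin{equation}\label{c}
c(x)=\tfrac12B(h,h)=B(x,x^-).
\end{equation}

\begin{lem}\label{semicontinuity}
Let $x=\sum_{j\geq k}x_j$ be the weight decomposition of a nilpotent element under a cocharacter $\mu$. Then $x_k$ is nilpotent and $c(x_k)\leq c(x)$.
\end{lem}

\begin{proof}
We have $x_k=\lim_{t\to0}t^{-k}\Ad(\mu(t))x$, and ranks are lower semicontinuous.
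\end{proof}

\subsection{Canonical extensions}\label{canonical}
The adjoint representation defines on $X$ a polarized variation of Hodge structures of weight zero, with Hodge norms $\|\cdot\|_z$. Let $(Y,E)$ be a log pair and $f:Y-E\to X$ a holomorphic map. The local monodromies of $f$ are quasi-unipotent, hence unipotent as $\Gamma$ is neat. We write $e^{N_i}\in\Gamma$ for the monodromy around $E_i$, which is defined up to conjugation in $\Gamma$, and we set $c_i=c(N_i)$.

By the nilpotent orbit theorem \cite{Sch}, the untwisted period map extends holomorphically across $E$, with values in the compact dual of $\cD$. Consequently the canonical extension of the system of Hodge bundles has the form $\cE=\cP\times^K\fg_\bC$, for a holomorphic principal $K$-bundle $\cP$ on $Y$. Its Higgs field is the adjoint action of a section
\[\theta\in\mathrm{H}^0\big(Y,(\cP\times^K\fp^+)\otimes\Omega^1_Y(\log E)\big),\]
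which is the differential of $f$ on $Y-E$. In a frame of $\cP$, the residue $x$ of $\theta$ at a point of $E_i$ is, up to a scalar, the $\fp^+$-component of a $\bG(\bC)$-conjugate of $N_i$. Lemma \ref{semicontinuity}, applied with $\mu=\zeta^{-1}$, gives
\begin{equation}\label{residue}
c(x)\leq c_i .
\end{equation}

The line bundle $\cL=\cP\times^K\det\fp^-$ extends the pull-back of the canonical bundle of $X$. On a transversal disc, the Hodge norm of a holomorphic section of $\cE\simeq\cE^\vee$ is bounded by a power of $\log|q|^{-1}$ \cite{Sch}. So a local frame $e$ of $\cL$ satisfies
\begin{equation}\label{norm}
\log\|e\|=O(\log\log|q|^{-1}).
\end{equation}
By lemma \ref{extension}, $-\log\|e\|^2$ is plurisubharmonic across $E$. In particular $\cL$ is big when $Y$ is projective and $f$ is generically immersive.

\begin{theorem}[Griffiths, Zuo \cite{Zuo}, cf. {\cite[corollary 3.7]{Bru}}]\label{kernel}
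Let $\cK$ be the kernel of the Higgs field of $\bigwedge^r\cE$. The logarithm of the Hodge norm of a local section of $\cK$ is plurisubharmonic. If $Y$ is projective, then $\cK^\vee$ is weakly positive.
\end{theorem}

On $Y-E$ the first assertion follows from Griffiths' curvature formula, and it persists across $E$ by lemma \ref{extension}. Now let $\cA\subset\cE$ be a $\theta$-stable coherent subsheaf of rank $r$. As $\theta$ is nilpotent, its trace on $\cA$ vanishes, so $\det\cA$ maps into $\cK$. Hence \emph{the Hodge metric induces on $\det\cA$ a singular metric of seminegative curvature}.

\subsection{The width of a local monodromy}
Call a non-zero nilpotent element $N\in\fg$ \emph{cuspidal} if $e^N\in\Gamma$ and if there is a holomorphic map $\phi$ from the upper half-plane $\bH$ to $\cD$ with $\phi(\tau+1)=e^N\phi(\tau)$. The non-zero $N_i$ above are cuspidal, with $q=e^{2\pi i\tau}$.

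\begin{theorem}[Schmid's $\Sl_2$-orbit theorem \cite{Sch}, see also \cite{CKS}]\label{SL2}
For $N$ and $\phi$ as above, there are $z_0\in\cD$ and $H\in\fp_{z_0}$ such that $(N,H,-\sigma_{z_0}N)$ is an $\mathfrak{sl}_2$-triple, the map $x+iy\mapsto e^{xN}y^{H/2}z_0$ is holomorphic, and
\[ y^{-H/2}e^{-xN}\phi(x+iy)\longrightarrow z_0\quad\text{as }y\to\infty,\text{ uniformly in }x.\]
\end{theorem}

The triple lies in $\fg_\bR$ because the $\Sl_2$-orbit of \cite{CKS} is compatible with morphisms and tensor products of variations, and so with the Lie bracket.

The eigenspaces of $H$ define the weight filtration of $N$, which depends only on $N$. Completing $N$ to an $\mathfrak{sl}_2$-triple over $\bQ$, one sees that this filtration is an element $\chi_N$ of $\cB$. By construction $(\chi_N)_{z_0}=H$.

\begin{lem}\label{zero-one}
In an apartment containing $\chi_N$, all the $\epsilon_i(\chi_N)$ belong to $\{0,\pm1\}$. In particular, the eigenvalues of $\ad H$ belong to $\{0,\pm1,\pm2\}$.
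\end{lem}

\begin{proof}
The Cauchy-Riemann equation of the orbit at $\tau=i$ reads $JH=-(N-\sigma_{z_0}N)$. Thus $|\ad H|(JH)=2JH$. On the other hand $JH=\sum\epsilon_i(\chi_N)J\iota(h_i)$, and lemma \ref{lift} concludes.
\end{proof}

Let $\Lambda\subset\fg$ be a $\Gamma$-stable lattice. The filtration $\chi_N$ induces lattices $\gr^t\Lambda$ in the graded pieces $\gr^t\fg$. Setting $d_t=\dim\gr^t\fg$, we have $c(N)=d_1+4d_2$ by \eqref{c}. Let $\delta_1$ and $\delta_2$ be the absolute values of the determinants, in bases of these lattices, of the isomorphisms
\begin{equation}\label{isos}
\ad N:\gr^{-1}\fg\to\gr^{1}\fg,\qquad \tfrac12(\ad N)^2:\gr^{-2}\fg\to\gr^2\fg .
\end{equation}

\begin{defn}
The \emph{width} of $N$ with respect to $\Lambda$ is $w(N)=(\delta_1\delta_2^2)^{1/c(N)}$.
\end{defn}

For $\Lambda=\mathfrak{sl}_2(\bZ)$ and $N=\left(\begin{smallmatrix}0&m\\0&0\end{smallmatrix}\right)$ one finds $w(N)=m$. In the situation of section \ref{canonical} we set $w_i=w(N_i)$, and $c_iw_i=0$ if $N_i=0$.

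\begin{prop}\label{width}
Assume that $\Gamma$ acts trivially on $\Lambda/n\Lambda$.
\begin{enumerate}
\item Every cuspidal $N$ satisfies $w(N)\geq n/\sqrt2$. If $(\ad N)^2\Lambda\subset2n^2\Lambda$, then $w(N)\geq n$.
\item If $n$ is odd, there is a $\Gamma$-stable lattice for which $w(N)\geq n$ for all cuspidal $N$.
\end{enumerate}
\end{prop}

\begin{proof}
By lemma \ref{zero-one}, $T:=\Ad(e^N)=1+\ad N+\frac12(\ad N)^2$. The maps \eqref{isos} are thus induced by $T-1$ and $\frac12(T-1)^2$. As $(T-1)\Lambda\subset n\Lambda$, we get $\delta_1\geq n^{d_1}$ and $\delta_2\geq(n^2/2)^{d_2}$. Hence $w(N)\geq n\cdot2^{-2d_2/c(N)}\geq n/\sqrt2$. Under the additional assumption, $\delta_2\geq n^{2d_2}$. This proves (1).

For (2) we modify $\Lambda$ at the prime $2$. The group $\Gamma$ is bounded in $\bG(\bQ_2)$, so it fixes the barycenter of a facet of the Bruhat-Tits building. Such a point becomes hyperspecial over a finite extension, cf. \cite[lemma 2.4]{Lar} and \cite{Serre}. There are therefore a finite extension $F/\bQ_2$, with ring of integers $O$, and a split semisimple $O$-model $\mathcal{G}$ of $\bG_F$, such that $\Gamma\subset\mathcal{G}(O)$.

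Let $N$ be cuspidal. By the Iwasawa decomposition of $\bG(F)$, the filtration $\chi_N$ is defined by a cocharacter of $\mathcal{G}$ over $O$. This cocharacter grades the lattice $\Lie\mathcal{G}$. The element $N$ lies in the last step $\fg^{\geq2}_{\chi_N}$ of the filtration, so it is homogeneous of degree $2$. Hence $\frac12(\ad N)^2$ is the component of degree $4$ of $T$, and it preserves $\Lie\mathcal{G}$.

Let $\Lambda'\subset\fg$ be the lattice which agrees with $\Lambda$ at the odd primes and with $\fg_{\bQ_2}\cap\Lie\mathcal{G}$ at $2$. It is $\Gamma$-stable and independent of $N$. Since $n$ is odd, $\Gamma$ acts trivially on $\Lambda'/n\Lambda'$, and $(\ad N)^2\Lambda'\subset n^2\Lambda'\cap2\Lambda'=2n^2\Lambda'$. We conclude by (1).
\end{proof}

\section{The potential attached to a lattice}\label{potential}

We fix a $\Gamma$-stable lattice $\Lambda\subset\fg$. The aim of this section is the following result.

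\begin{theorem}\label{Psi}
There is a $\Gamma$-invariant function $\Psi\geq0$ of class $C^1$ on $\cD$ such that:
\begin{enumerate}
\item $\ddb\Psi\leq2\omega$ in the sense of currents;
\item if $N$ is cuspidal and $\phi:\bH\to\cD$ is holomorphic with $\phi(\tau+1)=e^N\phi(\tau)$, then $\Psi(\phi(x+iy))\geq c(N)w(N)\,y-o(y)$ as $y\to\infty$, uniformly in $x$.
\end{enumerate}
\end{theorem}

\subsection{The degree of a filtration}
For a $\bQ$-subspace $W\subset\fg$ and $z\in\cD$, let $\deg_zW$ be minus the logarithm of the covolume of $\Lambda\cap W$ for $\|\cdot\|_z$, with $\deg_z0=0$. The number $\deg_z\fg$ does not depend on $z$. We shall use the classical inequality \cite{Stu, Gra}
\begin{equation}\label{supermodular}
\deg_zW+\deg_zW'\leq\deg_z(W\cap W')+\deg_z(W+W').
\end{equation}
For $\chi\in\cB$, and any $t_0$ such that $\fg_\chi^{\geq t_0}=\fg$, set
\begin{equation}\label{b}
b(\chi,z)=\sum_{t\in\bR}t\,\big(\deg_z\fg_\chi^{\geq t}-\deg_z\fg_\chi^{>t}\big)=t_0\deg_z\fg+\int_{t_0}^{\infty}\deg_z\fg_\chi^{\geq t}\,dt .
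\end{equation}
This is positively homogeneous in $\chi$, and $b(\gamma\chi,\gamma z)=b(\chi,z)$ for $\gamma\in\Gamma$. The hyperplanes $\alpha=\alpha'$, for $\alpha\neq\alpha'$ two weights, partition each chamber into finitely many relatively open convex cones, which we call \emph{cells}.

\begin{lem}\label{degree}
\begin{enumerate}
\item The function $b(\cdot,z)$ is concave on every apartment and linear on every cell.
\item For $\xi\in\fp_z$ and $z_t=\exp(t\xi)z$,
\[ b(\chi,z_t)=b(\chi,z)+t\,\langle\chi_z,\xi\rangle_z-\frac{t^2}{2}\,\big\langle|\ad\chi_z|\,\xi,\xi\big\rangle_z+O(t^3).\]
\item There is a constant $C_0$ such that, for every chamber $C$, every vertex $v$ of $C$, and all $\chi\in C$, $a\geq0$ and $z\in\cD$,
\[ b(\chi+av,z)\leq b(\chi,z)+a\,(b(v,z)+C_0).\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) To an enumeration $\alpha_1,\alpha_2,\dots$ of the weights attach the linear form
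\[\chi\mapsto\sum_j\alpha_j(\chi)(\deg_zW_j-\deg_zW_{j-1}),\qquad W_j=\fg_{\alpha_1}\oplus\dots\oplus\fg_{\alpha_j}.\]
Its value at $\chi$ is $b(\chi,z)$ if the sequence $\alpha_j(\chi)$ is non-increasing. If $\alpha_j(\chi)<\alpha_{j+1}(\chi)$, then exchanging $\alpha_j$ and $\alpha_{j+1}$ does not increase this value, by \eqref{supermodular}. So $b(\cdot,z)$ is the minimum of these linear forms, and it coincides with one of them on each cell.

(2) The operator $A=\ad\xi$ is self-adjoint at $z$, and $\|x\|_{z_t}=\|e^{-tA}x\|_z$. If $\Pi$ is the orthogonal projector onto $W_\bR$, then
\begin{align*}
\deg_{z_t}W-\deg_zW&=-\tfrac12\log\det\big(\Pi e^{-2tA}|_{W_\bR}\big)\\
&=t\tr(\Pi A)-t^2\|(1-\Pi)A\Pi\|^2+O(t^3),
\end{align*}
for the Hilbert-Schmidt norm. Insert this in \eqref{b}. Since $\tr A=0$, the coefficient of $t$ becomes $\tr(\ad\chi_z\circ A)=\langle\chi_z,\xi\rangle_z$. In the coefficient of $-t^2$, the block of $A$ going from the eigenvalue $a$ of $\ad\chi_z$ to the eigenvalue $a'<a$ is counted with weight $a-a'$. Write $\xi=\sum_u\xi_u$ with $[\chi_z,\xi_u]=u\xi_u$, so that $\xi_{-u}=-\sigma_z\xi_u$. This coefficient is then
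\[\sum_{u>0}u\,\|\ad\xi_{-u}\|^2=\tfrac12\sum_u|u|\,\|\xi_u\|_z^2=\tfrac12\big\langle|\ad\chi_z|\,\xi,\xi\big\rangle_z .\]

(3) By (2) and lemma \ref{lift}, the difference $b(\chi+av,z)-b(\chi,z)-a\,b(v,z)$ has zero differential in $z$, so it does not depend on $z$. For given $C$ and $z$ it is bounded by a multiple of $a$, as $b(\cdot,z)$ is Lipschitz by (1). Finally, there are finitely many chambers modulo $\Gamma$.
\end{proof}

\subsection{Construction of the potential}
Consider the even function
\[ r(t)=(1+|t|)\log(1+|t|)-|t| .\]
It is of class $C^2$, with $r''(t)=1/(1+|t|)$. It increases with $|t|$, faster than linearly. On an apartment we set
\[ R(\chi)=\tfrac12\sum_iB(h_i,h_i)\,r(\epsilon_i(\chi)).\]
Since the $h_i$ are canonical up to order and signs, this defines a $\bG(\bQ)$-invariant function on $\cB$, which is strictly convex on every apartment. We define
\[ \Psi(z)=\sup_{\chi\in\cB}\big(b(\chi,z)-R(\chi)\big).\]
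This function is $\Gamma$-invariant, and taking $\chi=0$ shows that $\Psi\geq0$.

\begin{ex}
For $\Lambda=\mathfrak{sl}_2(\bZ)$, one has $\Psi(x+iy)=4(y-1-\log y)$ when $y\geq1$, and $\Psi$ vanishes outside the $\Sl_2(\bZ)$-translates of this horoball.
\end{ex}

\begin{lem}\label{maximum}
For every $z$, the supremum is attained at a unique $\chi(z)\in\cB$. When $z$ stays in a compact set, $\chi(z)$ stays in a finite union of cells. The function $\Psi$ is of class $C^1$, and its differential at $z$ is that of $b(\chi,\cdot)$ for $\chi=\chi(z)$.
\end{lem}

\begin{proof}
Let $U\subset\cD$ be a relatively compact open set. A $\bQ$-subspace $W$ is determined by a generator of $\det(\Lambda\cap W)$, which is a vector of the lattice $\bigwedge^\bullet\Lambda$. So, for any real number $M$, only finitely many $W$ satisfy $\sup_{z\in U}\deg_zW\geq M$. For a vertex $v$, formula \eqref{b} reads
\[ b(v,z)=-2\deg_z\fg+\sum_{t=-1}^{2}\deg_z\fg_v^{\geq t},\]
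and the terms are uniformly bounded above on $U$. It follows that the set $\mathcal{V}$ of the vertices $v$ such that $\sup_{z\in U}b(v,z)\geq-C_0$ is finite.

Write $\chi\in\cB$ as a non-negative combination of the vertices of a chamber, and delete the terms whose vertex is not in $\mathcal{V}$. For $z\in U$ this does not decrease $b(\chi,z)$, by lemma \ref{degree}(3). It does not increase $R(\chi)$, since no $|\epsilon_i(\chi)|$ increases. So on $U$ the supremum may be taken over the finitely many faces of chambers spanned by elements of $\mathcal{V}$. As $R$ grows faster than linearly, it may even be taken over a fixed compact subset of each face. In particular it is attained.

Two maximizers lie in a common apartment, on which $b(\cdot,z)-R$ is strictly concave. They are therefore equal. Finally, $\Psi|_U$ is the maximum of a compact family of functions which is continuous for the $C^1$ topology, and at each point a single function of the family attains the maximum. Such a maximum is of class $C^1$, with the stated differential (Danskin's theorem).
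\end{proof}

\begin{proof}[Proof of theorem \ref{Psi}]
We begin with (1). Let $\kappa$ be a cell in a chamber $C\subset\fa$, and let $\langle\kappa\rangle$ be its linear span. Let $b_\kappa(z)$ be the linear form on $\langle\kappa\rangle$ which extends $b(\cdot,z)|_\kappa$, and set
\[\Psi_\kappa(z)=\max_{\chi\in\langle\kappa\rangle}\big(b_\kappa(z)(\chi)-R(\chi)\big).\]
This is the Legendre transform of $R|_{\langle\kappa\rangle}$ evaluated at $b_\kappa(z)$, so it is of class $C^2$ on $\cD$. Let $Z_\kappa=\{z:\chi(z)\in\kappa\}$. For $z\in Z_\kappa$, the point $\chi(z)$ is a local maximum of the concave function $b_\kappa(z)-R$, hence its global maximum. Therefore $\Psi=\Psi_\kappa$ and $d\Psi=d\Psi_\kappa$ at the points of $Z_\kappa$.

By lemma \ref{maximum}, $d\Psi$ is thus locally a continuous selection among finitely many maps of class $C^1$. It is therefore locally Lipschitz. Its distributional derivative is then its almost everywhere derivative, and it agrees with the derivative of $d\Psi_\kappa$ almost everywhere on $Z_\kappa$. So it is enough to prove that $\ddb\Psi_\kappa\leq2\omega$ at every point $z\in Z_\kappa$.

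Put $\chi=\chi(z)$ and $a_i=|\epsilon_i(\chi)|$, and let $\iota$ and $e_i$ be as in lemma \ref{lift}. The Hessian of a Legendre transform is the inverse of the Hessian of the original function. With lemma \ref{degree}(2), this gives for $\xi\in\fp_z$
\[\Hess\Psi_\kappa(\xi,\xi)=-\big\langle|\ad\chi_z|\,\xi,\xi\big\rangle+\max_{\eta\in\langle\kappa\rangle}\Big(2\langle\iota(\eta),\xi\rangle-\sum_i\frac{B(h_i,h_i)\,\epsilon_i(\eta)^2}{2(1+a_i)}\Big).\]
The maximum can only increase if $\eta$ runs through all of $\fa$, and it then equals $2\sum_i(1+a_i)\langle e_i,\xi\rangle^2$. On the other hand, the $Je_i$ are orthonormal eigenvectors of the semipositive operator $|\ad\chi_z|$, with eigenvalues $2a_i$. Hence
\[\Hess\Psi_\kappa(\xi,\xi)\leq2\sum_i\Big((1+a_i)\langle e_i,\xi\rangle^2-a_i\langle Je_i,\xi\rangle^2\Big).\]
When we add the same inequality for $J\xi$, the $a_i$ cancel:
\[\Hess\Psi_\kappa(\xi,\xi)+\Hess\Psi_\kappa(J\xi,J\xi)\leq2\sum_i\big(\langle e_i,\xi\rangle^2+\langle Je_i,\xi\rangle^2\big)\leq2\|\xi\|^2 .\]
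In view of \eqref{Levi}, this proves (1).\\

For (2), let $z_0$ and $H$ be given by theorem \ref{SL2}, and write $c=c(N)$, $w=w(N)$. At $z_0$, the adjoint of $\ad N$ is the lowering operator of the triple. The $\mathfrak{sl}_2$-relations then give $\|(\ad N)v\|=\|v\|$ if $v$ has $H$-weight $-1$, and $\|(\ad N)^2v\|=2\|v\|$ if $v$ has $H$-weight $-2$. So both maps \eqref{isos} are isometries at $z_0$, and for $t=1,2$ the covolume of $\gr^{-t}\Lambda$ is $\delta_t$ times that of $\gr^t\Lambda$. Hence
\[ b(\chi_N,z_0)=\log\delta_1+2\log\delta_2=c\log w .\]
The element $e^{xN}y^{H/2}$ preserves the filtration $\chi_N$ and acts on $\gr^t\fg_\bR$ by $y^{t/2}$. Therefore $b(\chi_N,e^{xN}y^{H/2}z)=b(\chi_N,z)+c\log y$ for all $z$, and theorem \ref{SL2} yields
\[ b(\chi_N,\phi(x+iy))=c\log(wy)+o(1).\]
By lemma \ref{zero-one} and \eqref{c}, we have $R(t\chi_N)=c\,r(t)$. Testing the supremum at $t\chi_N$, with $t=wy-1$ and $y$ large, we obtain
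\[\Psi(\phi(x+iy))\geq c\,\big(wy-1-\log(wy)\big)-o(y).\qedhere\]
\end{proof}

\begin{cor}\label{slope}
In the situation of section \ref{canonical}, let $e$ be a local frame of $\cL$ and $q_i$ a local equation of $E_i$. Then the function
\[-\log\|e\|^2-\frac12\,\Psi\circ f-\sum_i\frac{c_iw_i}{8\pi}\log|q_i|^2\]
is plurisubharmonic across $E$. In particular, if $Y$ is projective, the class $\cL-\sum_i\frac{c_iw_i}{8\pi}E_i$ is pseudoeffective.
\end{cor}

\begin{proof}
The function is plurisubharmonic off $E$ by theorem \ref{Psi}(1). On a transversal disc we have $y=-\frac1{4\pi}\log|q|^2$. By \eqref{norm} and theorem \ref{Psi}(2), or by $\Psi\geq0$ when $N_i=0$, lemma \ref{extension} applies.
\end{proof}

\section{Differential forms with controlled poles}\label{forms}

We keep the notations of section \ref{canonical} and assume that $f$ is not constant. We extract from $\theta$ two tensors whose poles along $E_i$ are bounded in terms of $c_i$.

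\subsection{The instability flag}
Let $\lambda$ be a cocharacter of $K$. For a representation $V$ of $K$, we write $V_j$ for the space of weight $j$ under $\lambda$, and $V_{\geq j}=\bigoplus_{j'\geq j}V_{j'}$. Let $Q_\lambda\subset K$ be the parabolic subgroup with Lie algebra $(\fk_\bC)_{\geq0}$, and $M_\lambda$ the centralizer of $\lambda$ in $K$. The character
\[\lambda^*=\prod_j\det\big((\fg_\bC)_{\geq j}/(\fg_\bC)_{\geq j+1}\big)^j\]
of $Q_\lambda$ has derivative $B(\lambda,\cdot)$, so it depends additively on $\lambda$. As $\det\fg_\bC$ is trivial, $\lambda^*$ is also the product of the characters $\det(\fg_\bC)_{\geq j}$, $j\in\bZ$, almost all of which are trivial.

For $k>0$, let $V(\lambda,k)$ be the set of the $v\in V_{\geq k}$ such that $P(v_k)\neq0$ for some homogeneous polynomial $P$ of positive degree on $V_k$ satisfying
\begin{equation}\label{semi-invariant}
P(gu)=\lambda^*(g)^aP(u)\qquad(g\in M_\lambda,\ u\in V_k)
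\end{equation}
with an integer $a>0$. The following statement is the stratification of the null cone, for the norm defined by $B$ on cocharacters.

\begin{theorem}[Kempf, Hesselink, Kirwan, Ness, cf. \cite{Kempf, Hes, Ness} and {\cite[\S\S12--13]{Kir}}]\label{Kempf}
Let $V$ be a representation of $K$ in which every orbit has $0$ in its closure. There are finitely many pairs $(\lambda,k)$ such that the sets $K\cdot V(\lambda,k)$ form a partition of $V-\{0\}$ into locally closed algebraic subsets, and such that the natural maps $K\times^{Q_\lambda}V(\lambda,k)\to K\cdot V(\lambda,k)$ are isomorphisms.
\end{theorem}

\begin{prop}\label{tensor}
There are integers $l,m\geq1$, a line bundle $\cN$ which is a tensor product of determinants of $\theta$-stable subsheaves of $\cE$, and a non-zero section $s$ of
\[\cN\otimes\cL^{-4l}\otimes(\Omega^1_Y)^{\otimes m}\otimes\mathcal{O}_Y\Big(l\sum_ic_iE_i\Big).\]
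Moreover, if $Y=\bC$ with coordinate $t$, then $\|s(\partial_t^{\otimes m})\|\leq C\|f'\|^m$ on $Y-E$ for the Hodge metrics, where $C$ is a constant.
\end{prop}

\begin{proof}
\emph{Reduction of the structure group.} Let $p=\dim Y$ and $V=\fp^+\otimes\bC^p$. Theorem \ref{Kempf} applies to $V$, since $\zeta$ acts with weight one. The sets $V(\lambda,k)$ are $\Gl_p$-stable by their definition. So the strata are $\Gl_p$-stable, and their projections to $K/Q_\lambda$ are $\Gl_p$-invariant.

In local frames of $\cP$ and $\Omega^1_Y(\log E)$, the Higgs field is a holomorphic map to $V$, which is not identically zero. Outside a proper analytic subset of $Y$, it takes its values in a single stratum $K\cdot V(\lambda,k)$. We thus get a meromorphic section of $\cP/Q_\lambda$. As $K/Q_\lambda$ is projective, this section is holomorphic on an open set $Y^\circ$ whose complement is analytic of codimension at least two. Over $Y^\circ$ it reduces $\cP$ to $Q_\lambda$, and in the frames of this reduction $\theta$ has its coefficients in $\fp^+_{\geq k}$. Let $\theta_k$ be its image modulo $\fp^+_{\geq k+1}$. At a general point, some polynomial $P$ as in \eqref{semi-invariant} does not vanish on $\theta_k$. Squaring $P$, we may assume that $a$ is even. Let $m=\deg P$ and $l=ak/2$.

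\emph{The section.} View $P$ as a linear form on $V_k^{\otimes m}=(\fp_k^+)^{\otimes m}\otimes(\bC^p)^{\otimes m}$. One of its components is a linear form $\Phi$ on $(\fp^+_k)^{\otimes m}$ which satisfies \eqref{semi-invariant} and for which
\[ s:=(\Phi\otimes\mathrm{id})(\theta_k^{\otimes m})\]
is not identically zero. The group $Q_\lambda$ acts on $\fp^+_{\geq k}/\fp^+_{\geq k+1}$ through $M_\lambda$. So $s$ is a section of $\cM^a\otimes\Omega^1_Y(\log E)^{\otimes m}$ over $Y^\circ$, where $\cM$ is the line bundle attached to $\lambda^*$.

\emph{The line bundle.} Let $\mu=\lambda-k\zeta$. As $\zeta$ is central in $K$, we have $Q_\mu=Q_\lambda$, so the filtration of $\fg_\bC$ by $\mu$-weights defines subbundles of $\cE|_{Y^\circ}$. They are $\theta$-stable, because the $\mu$-weights of $\fp^+_{\geq k}$ are non-negative. Being meromorphic, they extend to saturated $\theta$-stable subsheaves of $\cE$. Let $\cN$ be the $a$-th power of the product of their determinants; over $Y^\circ$ it is attached to $(\mu^*)^a$. Since $\zeta^*$ defines $\cL^{-2}$, we find $\cM^a=\cN\otimes\cL^{-2ak}=\cN\otimes\cL^{-4l}$.

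\emph{The poles.} On a transversal disc in $Y^\circ$ centered on $E_i$, write
\[\theta_k=x\,\frac{dq}{q}+\eta ,\]
where $x\in\fp_k^+$ is constant and $\eta$ is a holomorphic section of $\fp^+_k\otimes\Omega^1_Y$ over the disc. By \eqref{residue} and lemma \ref{semicontinuity}, $c(x)\leq c_i$. If $x=0$, then $s$ has no pole on the disc. Otherwise, $x$ being homogeneous for $\zeta$ and $\lambda$, the graded Jacobson-Morozov theorem provides a triple $(x,h,x^-)$ in which $h$ commutes with $\zeta$ and $\lambda$. Thus $h$ is a cocharacter of $M_\lambda$. Its weights on $\fp^+$ are non-negative, because $\ad x$ kills the abelian algebra $\fp^+$. Consequently
\[ h(\sqrt q)\cdot\theta_k=x\,dq+h(\sqrt q)\cdot\eta\]
is bounded. By \eqref{semi-invariant}, so is $\sqrt{q}^{\,aB(\lambda,h)}s$. Now \eqref{c} gives
\[ B(\lambda,h)=B([\lambda,x],x^-)=k\,B(x,x^-)=k\,c(x).\]
Hence $s$, seen as a section with values in $(\Omega^1_Y)^{\otimes m}$, has a pole of order at most $akc_i/2=lc_i$ along $E_i$. It extends from $Y^\circ$ to $Y$ by Hartogs' theorem.

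\emph{The norm.} If $Y=\bC$, then $Y^\circ=Y$. On $Y-E$ the Hodge metric comes from a reduction of $\cP$ to a maximal compact subgroup of $K$, and this subgroup is transitive on $K/Q_\lambda$. So at each point some frame belongs to both reductions. In such a frame, the last assertion is the boundedness of the linear form $\Phi$.
\end{proof}

\subsection{Symmetric differentials}
The next proposition is the construction of \cite{VZ, Bru}, together with a bound on its poles.

\begin{prop}\label{symmetric}
If $Y$ is projective, there are an integer $k\geq1$, a weakly positive torsion-free sheaf $\cF$ and a non-zero map $\cF\otimes\cL\big(-\sum_i\lfloor c_i/2\rfloor E_i\big)\to S^k\Omega^1_Y$.
\end{prop}

\begin{proof}
Let $d=\dim\cD$. Complete a non-zero $x\in\fp^+$ to a triple with $h\in\fk_\bC$ and $x^-\in\fp^-$. The line $\det\fp^-\subset\bigwedge^d\fg_\bC$ is killed by $x^-$, and its $h$-weight is $-\frac12B(\zeta,h)=-\frac12c(x)$. So $x^j$ kills this line if and only if $j>c(x)/2$.

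Consider the iterates $\theta^k:\cL\to\bigwedge^d\cE\otimes S^k\Omega^1_Y(\log E)$, and take the largest $k$ with $\theta^k\neq0$. By the above $k\geq1$, and by maximality $\theta^k$ has its coefficients in the kernel $\cK$ of the Higgs field. On a transversal disc centered on $E_i$, write $\theta=x\,dq/q+\eta$, with $x$ constant and $\eta$ holomorphic. The coefficients of $\eta$ commute with $x$. The binomial formula and \eqref{residue} then show that $\theta^k$, seen with values in $S^k\Omega^1_Y$, has a pole of order at most $c_i/2$. We take $\cF=\cK^\vee$, cf. theorem \ref{kernel}.
\end{proof}

\section{Proof of the main theorem}

Theorems \ref{main} and \ref{main-cotangent} will follow from a criterion in terms of widths.

\begin{theorem}\label{precise}
Let $X=\Gamma\backslash\cD$ with $\Gamma$ neat, let $(Y,E)$ be a log pair and let $f:Y-E\to X$ be a holomorphic map. Assume that, for some $\Gamma$-stable lattice, all the non-zero $N_i$ have width at least $\nu$.
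\begin{enumerate}
\item If $Y$ is projective, $f$ is generically immersive and $\nu>2\pi$, then $Y$ is of general type.
\item If moreover $\nu>4\pi$, then $\Omega^1_Y$ is big.
\item If $Y=\bC$ and $\nu>2\pi$, then $f$ is constant.
\end{enumerate}
\end{theorem}

\begin{proof}
In cases (1) and (2), $\cL$ is big, and $\cL-\frac{\nu}{8\pi}\sum c_iE_i$ is pseudoeffective by corollary \ref{slope}. Hence
\begin{equation}\label{big}
\cL-t\sum_ic_iE_i\ \text{ is big for }\ 0\leq t<\frac{\nu}{8\pi}.
\end{equation}
Proposition \ref{tensor} gives a non-zero map
\[\cN^{-1}\otimes\cL^{4l}\Big(-l\sum_ic_iE_i\Big)\longrightarrow(\Omega^1_Y)^{\otimes m}.\]
The line bundle $\cN^{-1}$ is pseudoeffective, by the remark following theorem \ref{kernel}. If $\nu>2\pi$, then \eqref{big} holds for $t=1/4$, so the source of this map is big. Theorem \ref{CP} gives (1). If $\nu>4\pi$, then \eqref{big} holds for $t=1/2$, and (2) follows from proposition \ref{symmetric} and lemma \ref{big-criterion}.

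In case (3), suppose that $f$ is not constant. Let $s$ be given by proposition \ref{tensor}, let $\rho=2\pi/\nu<1$, and set
\[ u=\log\|s(\partial_t^{\otimes m})\|^2-2l\rho\,\Psi\circ f .\]
Locally, write $s(\partial_t^{\otimes m})=g\cdot e_\cN\otimes e^{-4l}$ with $e_\cN$ and $e$ frames of $\cN$ and $\cL$. Put $\varphi=-\log\|e\|^2$. Then
\[ u=\log\|e_\cN\|^2+\Big(\log|g|^2+4l\rho\,\big(\varphi-\tfrac12\Psi\circ f\big)\Big)+4l(1-\rho)\,\varphi .\]
The three terms are subharmonic across $E$. For the second one, this follows from corollary \ref{slope}, since the pole of $g$ at $E_i$ has order at most $lc_i\leq4l\rho\cdot c_iw_i/8\pi$. Together with the last assertion of proposition \ref{tensor} and $\Psi\geq0$, this yields inequalities of currents on $\bC$
\[\ddb u\geq4l(1-\rho)f^*\omega\geq\varepsilon\,e^{u/m}\,i\,dt\wedge d\bar t\]
for some $\varepsilon>0$. By the Ahlfors-Schwarz lemma \cite[\S3]{Dem}, $u\equiv-\infty$. This contradicts $s\neq0$.
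\end{proof}

Let now $X$ have level $n$, with $n=7$ or $n\geq9$. By lemma \ref{level-lemma}, the positive-dimensional strata of $\XBB$ are neat and have level $n$. By proposition \ref{width}, each of them admits a lattice for which all widths are at least $\nu$, where $\nu=n$ if $n$ is odd and $\nu=n/\sqrt2$ if $n$ is even. In both cases $\nu\geq7>2\pi$.

A subvariety of $\XBB$ has a smooth dense open subset contained in one stratum. Applying theorem \ref{precise}(1) to a log-compactification of this open subset, we see that the subvariety is of general type. If $n\in\{13,15\}$ or $n\geq17$, then $\nu\geq18/\sqrt2>4\pi$, and theorem \ref{precise}(2) gives the first case of theorem \ref{main-cotangent}.

Let $f:\bC\to\XBB$ be holomorphic, and choose a stratum of smallest dimension whose closure contains $f(\bC)$. The boundary of a stratum is a finite union of closures of smaller strata. So $f$ maps the complement of a closed discrete set $E$ into the chosen stratum. By theorem \ref{precise}(3), $f$ is constant. By Brody's theorem, $\XBB$ is Kobayashi hyperbolic.\\

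It remains to give the counterexamples. The modular curves $X(4)$, $X(5)$ and $X(6)$ have genus $0$, $0$ and $1$, and a group of level $6$ also has levels $1$, $2$ and $3$. This settles $n\leq6$. For $n=8$, let $(x,h,x^-)$ be the standard basis of $\mathfrak{sl}_2(\bQ)$, and let $\Lambda$ be the lattice with basis $(x,4h,32x^-)$. In this basis, an element $\left(\begin{smallmatrix}a&b\\32c&d\end{smallmatrix}\right)$ of $\Gamma_0(32)$ acts by
\[\begin{pmatrix}a^2&-8ab&-32b^2\\-8ac&1+64bc&8bd\\-32c^2&8cd&d^2\end{pmatrix}.\]
Since $a$ and $d$ are odd, this is the identity modulo $8$. So $\Gamma_0(32)/\{\pm1\}$ has level $8$, whereas $X_0(32)$ has genus one. The proof of theorem \ref{main} is complete.

\section{The case of the Siegel modular varieties}\label{Siegel}

Let $V_\bZ$ be a lattice of rank $2g$ with a non-degenerate alternating form, not necessarily unimodular, and let $n\geq3$. Let $\Gamma$ be the image in the adjoint group of the group of the symplectic automorphisms of $V_\bZ$ which are trivial modulo $n$. When the form is unimodular, $\Gamma\backslash\cD=\cA_g(n)$. We take $\Lambda=\mathfrak{sp}(V_\bQ)\cap\End(V_\bZ)$.

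\begin{lem}\label{Siegel-width}
Every cuspidal element $N$ has width at least $n$.
\end{lem}

\begin{proof}
Since $\fg\simeq S^2V_\bQ$, lemma \ref{zero-one} shows that the eigenvalues of $H$ on $V_\bR$ belong to $\{0,\pm1\}$. So $N^2=0$ on $V_\bQ$. One of the two lifts $\pm(1+N)$ of $e^N$ is trivial modulo $n$, and its eigenvalues show that it is $1+N$. Hence $N\in n\End(V_\bZ)$. For $x\in\Lambda$ we get
\[(\ad N)^2x=-2NxN\in2n^2\Lambda ,\]
and proposition \ref{width}(1) applies.
\end{proof}

The positive-dimensional strata of the Baily-Borel compactification of $\cA_g(n)$ are copies of $\cA_{g'}(n)$ with $1\leq g'\leq g$. The argument of the previous section, with $\nu=n$, therefore gives the following statement, which contains the remaining case of theorem \ref{main-cotangent}.

\begin{theorem}
Let $g\geq1$. For $n\geq7$, the Baily-Borel compactification of $\cA_g(n)$ is Kobayashi hyperbolic and all its subvarieties are of general type. For $n\geq13$, their smooth projective models have a big cotangent bundle.
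\end{theorem}

Conversely, let $n\leq6$. Taking the product of a variable elliptic curve with a fixed abelian variety of dimension $g-1$ gives a non-constant map $\cA_1(n)\to\cA_g(n)$ of coarse moduli spaces. Its image is a curve of geometric genus at most one. This completes the proof of theorem \ref{main-Ag}.

Finally, let $A$ be as in corollary \ref{function-fields}, with $n\geq7$. The choice of a polarization gives a non-constant period map from a dense open subset of the curve to one of the quotients $\Gamma\backslash\cD$ above. By lemma \ref{Siegel-width} and theorem \ref{precise}(1), the curve has genus at least two, which is a contradiction.

\end{document}
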